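# The wake of a driven tracer in the symmetric exclusion process

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study a tracer pulled by a constant force through the symmetric simple exclusion process on $\mathbb Z^d$, $d\ge2$. For every force and every density below one, we determine the stationary density profile far behind the tracer. At distance $n$, the leading correction to the bulk density is a multiple of the transverse Laplacian of a heat kernel, which has size $n^{-(d+1)/2}$ and width $\sqrt n$. The amplitude is non-zero outside a discrete set of densities, and at small densities its sign corresponds to depletion. This establishes the exponent and the shape of the wake predicted in the physics literature by closure approximations.

## 1 Introduction

In this paper we determine how a particle that is pulled through a lattice gas deforms the gas at large distances. We begin with the model.

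Fix $d\ge2$ and $\kappa,\lambda>0$. Let $\mathcal U$ be the set of unit vectors of $\mathbb Z^d$, and put $\mathbb Z^d_*=\mathbb Z^d\setminus\{0\}$. Bath particles jump at rate $1$ to each empty neighbouring site. One further particle, the **tracer**, jumps in direction $e\in\mathcal U$ at rate
$$p(e)=\kappa\exp(\lambda\, e\cdot e_1),$$
provided that the target is empty. Let $X_t$ be its position, with $X_0=0$, and let $\xi_t(x)\in\{0,1\}$ be the occupation of $X_t+x$ for $x\in\mathbb Z^d_*$. Define a bijection $S_e$ of $\mathbb Z^d_*$ by $S_e(e)=-e$ and $S_e(x)=x-e$ for $x\ne e$. Then $(\xi_t)$ is a Markov process with generator
$$\mathcal Lf(\xi)=\sum_{\{x,y\}}\big[f(\xi^{xy})-f(\xi)\big]+\sum_{e\in\mathcal U}p(e)(1-\xi(e))\big[f(\xi\circ S_e^{-1})-f(\xi)\big].$$
The first sum is over the edges of $\mathbb Z^d_*$, and $\xi^{xy}$ is $\xi$ with the values at $x$ and $y$ exchanged. We let $\xi_0$ have the Bernoulli product law $\pi_\rho$ with density $\rho\in[0,1)$.

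For $\rho>0$ the measure $\pi_\rho$ is not invariant, and no formula for the steady state is known. We are interested in the **density profile**
$$h(x)=\lim_{t\to\infty}\mathbb E[\xi_t(x)]-\rho .$$
Bénichou, Cazabat, De Coninck, Moreau and Oshanin [3, 4] predicted that for $d=2$ the profile decays rapidly in front of the tracer, but only like $n^{-3/2}$ at distance $n$ behind it. For soft colloids, Démery, Bénichou and Jacquin [6] found the exponent $(d+1)/2$. Poncet, Bénichou, Démery and Oshanin [15] computed the transverse shape and argued that it is universal among diffusive systems which conserve particles. These derivations replace the many-body dynamics by a closed approximate equation.

Our first result gives the exponent and the shape without approximation. Let $\mathcal G_t$ be the centred Gaussian density on $\mathbb R^{d-1}$ with covariance $tI$, so that
$$\Delta\mathcal G_t(y)=\frac1t\Big(\frac{|y|^2}{t}-(d-1)\Big)\mathcal G_t(y).$$

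**Theorem 1.1 (Shape of the wake).** *Let $d\ge2$, $\kappa,\lambda>0$ and $\rho\in[0,1)$. As $t\to\infty$, the law of $\xi_t$ converges, $X_t/t\to ve_1$ almost surely for some $v>0$, and $\operatorname{Var}(X_t\cdot e_2)/t$ has a finite limit $\sigma^2$. Set $D=(2+\sigma^2)/v$. There exists $A=A(\rho)\in\mathbb R$ such that for every $\varepsilon>0$,*
$$h(-n,y)=A\,\Delta\mathcal G_{Dn}(y)+O\big(n^{-(d+2)/2+\varepsilon}\big)\tag{1.1}$$
*as $n\to\infty$, uniformly in $y\in\mathbb Z^{d-1}$. On the half-space $\{x_1\ge0\}$, the function $h$ decays faster than any power of $|x|$.*

The first assertions give a meaning to (1.1) and are proved along the way. Our second result concerns the size of the leading term.

**Theorem 1.2 (Amplitude of the wake).** *Fix $d\ge2$ and $\kappa,\lambda>0$. The function $A$ is infinitely differentiable on $[0,1)$ and satisfies $A(0)=0<A'(0)$. It has finitely many zeros in $[0,\rho_1]$ for every $\rho_1<1$.*

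**Remark 1.3.** On the axis, (1.1) gives
$$n^{(d+1)/2}\,h(-ne_1)\longrightarrow-(d-1)(2\pi)^{-(d-1)/2}D^{-(d+1)/2}A .$$
Thus the exponent $(d+1)/2$ is exact outside a discrete set of densities, and the limit is negative for small $\rho>0$. We do not prove that $A>0$ at every positive density.

### 1.1 Related work

Without a force, $\pi_\rho$ is reversible and the tracer satisfies an invariance principle [10]. In one dimension the driven tracer moves on the scale $\sqrt t$ [12]. For $d\ge3$, Loulakis [13] proved a form of the Einstein relation, which concerns the limit of small force. Wang [19] studied a variant with removal of particles. Komorowski and Olla [11] constructed steady states for environments with a spectral gap, a property that the exclusion process lacks. We know of no earlier rigorous result on the decay of $h$ for $d\ge2$. The decoupling approximation is described and compared with simulations in [5].

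We keep track of the explored part of the environment by an infected set. This device was used for random walk on dynamical percolation in [14, 7], and for the biased walk by Andres, Gantert, Schmid and Sousi [1]. There the infected set empties because edges are refreshed. Here it never empties, and the tracer has to outrun it. Regeneration by outrunning particles appears in [2, 9] for one-dimensional walks that do not act on the exclusion process.

Several other ingredients are classical. Deducing ballisticity from reversibility through a spectral bound is familiar from biased walks among conductances [16]. Our repeated trials follow the scheme of Sznitman and Zerner [17]. The expansion in Section 4.3 is that of Tikhomirov [18].

### 1.2 Overview of proof ideas

We represent particles and holes as stirred labels, and reveal the type of a label only when the tracer examines it. A Feynman–Kac bound shows that the tracer advances whenever there are holes near it. Since the unrevealed labels supply holes, we can show that the tracer often reaches the front of the infected set. From there it escapes with positive probability. As a consequence, the process forgets its past almost exponentially fast.

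We then write $h$ as the difference of two Green functions, those of a newly revealed particle and of a newly revealed hole. The leading terms cancel. The first order term is a time derivative up to higher order corrections, and so it cancels after integration in time. The second order term gives (1.1).

The rate at which the past is forgotten makes $v^2A$ a quasi-analytic function of $\rho$. It therefore suffices to show that $A'(0)>0$, which is a problem about a single random walk.

### 1.3 Organisation

Section 2 contains the construction and the first estimates, and Section 3 the regeneration argument. Theorem 1.1 is proved in Section 4 and Theorem 1.2 in Section 5.

### 1.4 Open problems

**Question 1.4.** Is $A(\rho)>0$ for all $\rho\in(0,1)$?

**Question 1.5.** Does $h(ne_1)$ decay exponentially for $d=2$, as predicted in [3, 4]? Our bound loses logarithmic factors in the exponent.

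## 2 The infected set of the driven tracer

Throughout, we fix $\rho_1<1$ and take $\rho\in[0,\rho_1]$. Constants $c,C>0$ may change from line to line. They may depend on $d,\kappa,\lambda,\rho_1$ and on auxiliary parameters that have been fixed, but not on $\rho$. Put
$$\Lambda(t)=\log(t+16)\,\log\log(t+16),\qquad\varphi(t)=t/\Lambda(t)^2 .$$
We write $\psi(t)$ for any bound of the form $C\exp(-c\varphi(t))$. Such bounds are stable under polynomial factors, roots, linear changes of $t$ and summation of tails. For a process $Y$ we write $Y^1_t=Y_t\cdot e_1$, and we set $H_K=\{x\in\mathbb Z^d_*:x_1\le K\}$.

### 2.1 Construction

We work in the frame of the tracer. Attach a rate $1$ Poisson clock to every edge of $\mathbb Z^d$, including the edges at the origin, and a **jump clock** of rate $p(e)$ to every $e\in\mathcal U$. The clocks are independent and run on the whole time axis.

A ring of the edge $\{0,e\}$, or of the jump clock of $e$, is an **examination** of the site $e$. Examinations occur at total rate $\beta=2d+\sum_ep(e)$. Each carries an independent Bernoulli($\rho$) **mark**. The clocks and marks form the **noise**, and $\mathcal F_t$ is generated by the noise up to time $t$.

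The **process started at time $s$** uses the noise in $(s,\infty)$. Every site of $\mathbb Z^d_*$ carries a label, and initially no label is infected.

- When an edge of $\mathbb Z^d_*$ rings, its two labels are exchanged.
- When a label is examined for the first time, it becomes **infected** and takes the mark as its colour. Colour $0$ stands for a hole.
- When the jump clock of $e$ rings and the label at $e$ has colour $0$, the tracer jumps by $e$ and all labels are moved by $S_e$.

Let $X^{[s]}_t$ be the displacement of the tracer, and let $I^{[s]}_t$ be the set of sites with infected labels. We omit the superscript when $s=0$, and write $J_t$ for the number of jumps of $X$ up to time $t$.

Alternatively, one can give all labels independent Bernoulli($\rho$) colours at the start and ignore the marks. This does not change the joint law of the clocks, the trajectories and the colours of infected labels. The colours then form the process $(\xi_t)$. Given the clocks and the colours revealed so far, the remaining colours are independent Bernoulli($\rho$) variables.

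The **free walk** $B$ of a label jumps by $e$ whenever the edge $\{z,z+e\}$ rings, where $z$ is the current site of the label. From any stopping time on, $B$ is a simple random walk of rate $1$ per direction, independent of the past. The clocks at the origin are included to make this exact. By construction,
$$\text{while a label is not examined, its position has the increments of }B-X.\tag{2.1}$$
Doob's inequality gives
$$\mathbb P\Big(\sup_{s\le t}B^1_s\ge b\Big)\le\exp(-\theta b+2\theta^2t),\qquad0\le\theta\le1.\tag{2.2}$$
The number of steps made in time $t$ by a label, or by the tracer, is dominated by a Poisson variable of mean $(2d+\beta)t$. We use this without further comment.

### 2.2 A lower bound on the displacement

For finitely supported $w:\mathbb Z^d_*\to[0,\infty)$, put
$$\|w\|=\sum_xw(x)\log(2+|x|),\qquad\mathcal A_t(w)=\int_0^t\sum_xw(x)(1-\xi_s(x))\,ds.$$

**Lemma 2.1.** *There is $c_0>0$ such that for $t\ge2$, $u\ge0$ and $\|w\|\le1$,*
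$$\mathbb P\Big(X^1_t\le c_0\big(J_t+t/\log t+\mathcal A_t(w)\big)-u\Big)\le\mathrm e^{-\lambda u}+C\mathrm e^{-ct^2}.$$

*Proof.* We first show that for some $c_1>0$ and all $\|w\|\le2$,
$$\mathbb E\exp\big(-\lambda X^1_t+c_1J_t+c_1\mathcal A_t(w)\big)\le1.\tag{2.3}$$
Let $\mathcal S$ be the first sum in $\mathcal L$. By the Feynman–Kac formula, the expectation equals $\langle1,\mathrm e^{t\mathcal H}1\rangle$ in $L^2(\pi_\rho)$, where $\mathcal H$ is the following bounded perturbation of $\mathcal S$:
$$\mathcal Hf=\mathcal Sf+\sum_e(1-\xi(e))\big[\kappa\mathrm e^{c_1}f(\xi\circ S_e^{-1})-p(e)f\big]+c_1\sum_xw(x)(1-\xi(x))f.$$
It suffices to prove that $\langle f,\mathcal Hf\rangle\le0$.

Set $a(x)=\|(1-\xi(x))f\|_2$. Since $\pi_\rho$ is invariant under bijections of the sites,
$$|a(x)-a(y)|\le\|f(\xi^{xy})-f\|_2,\qquad\|(1-\xi(e))f(\xi\circ S_e^{-1})\|_2=a(-e).$$
The Cauchy–Schwarz inequality therefore gives
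$$-\langle f,\mathcal Hf\rangle\ge\mathcal E-\kappa(\mathrm e^{c_1}-1)\sum_ea(e)^2-c_1\sum_xw(x)a(x)^2,$$
where
$$\mathcal E=\frac12\sum_{\{x,y\}}(a(x)-a(y))^2+\kappa\big(\mathrm e^{\lambda/2}a(e_1)-\mathrm e^{-\lambda/2}a(-e_1)\big)^2 .$$
As $d\ge2$, the effective resistance between $e_1$ and $x$ in $\mathbb Z^d_*$ is at most $C\log(2+|x|)$. Hence $(a(x)-a(e_1))^2\le C\log(2+|x|)\,\mathcal E$. Taking $x=-e_1$ and using the last term of $\mathcal E$ with $\lambda>0$, we get $a(e_1)^2\le C\mathcal E$. Thus $a(x)^2\le C\log(2+|x|)\,\mathcal E$ for all $x$, and (2.3) follows for small $c_1$.

Now let $w_0$ be constant on the segment $\{ne_1:1\le n\le\lceil2t^2\rceil\}$ and zero elsewhere, with $\|w_0\|=1$. The probability of more than $t^2$ examinations by time $t$ is at most $C\mathrm e^{-ct^2}$. As long as there are at most $t^2$, at least half of the segment is uninfected. So at each fixed time $s\le t$, the fraction of holes in the segment is at least $(1-\rho_1)/4$, except with probability $C\mathrm e^{-ct^2}$.

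By Fubini's theorem and Markov's inequality, $\mathcal A_t(w_0)\ge ct/\log t$ with the same exceptional probability. Apply (2.3) to $w+w_0$. ∎

Together with (2.2), the lemma shows that for every fixed $K$ and every label,
$$\mathbb P(B^1_t-X^1_t\ge-K)\le\psi(t).\tag{2.4}$$

### 2.3 Escape from a half-space

Let $\tau_y$ be the first examination time of the label that starts at $y$, and let $T_K=\inf_{y\in H_K}\tau_y$.

**Lemma 2.2.** *For every integer $K\ge1$ there are $q_K,C_K>0$ such that $\mathbb P(T_K=\infty)\ge q_K$ and, for all integers $t\ge2$,*
$$\mathbb P(t<T_K<\infty)\le C_K\mathrm e^{-ct/\log^2t},\qquad\mathbb E\big[\mathrm e^{cJ_{T_K}/\log t};\,T_K\le t\big]\le C_K.$$

*Proof.* We claim that for integers $n\ge1$ and $j\ge0$,
$$\mathbb P(n-1<\tau_y\le n,\ J_n=j)\le C\exp\Big(y_1^+-c\sqrt{|y|}-\frac{cj}{\log(n+1)}-\frac{cn}{\log^2(n+1)}\Big).\tag{2.5}$$
If $j+|y|\ge C_1n$ with $C_1$ large, this is a Poisson tail bound. Otherwise we may assume that $n\ge2$. Put $m=j+n/\log n\le Cn$.

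By Lemma 2.1, after discarding probability $C\mathrm e^{-cm}$, we have $X^1_n\ge c_0m/2$ on $\{J_n=j\}$, and there are at most $c_0m/4$ examinations in $(n-1,n]$. By (2.1), the event in (2.5) then requires
$$\sup_{s\le n}B^1_s\ge c_0m/4-1-y_1.$$
Take $\theta$ in (2.2) to be a small multiple of $m/n$. This gives the bound $C\exp(y_1^+-cm^2/n)$. Since $m^2/n\ge m/\log n$ and $|y|\le C_1n$, the claim follows. Summing (2.5) over $y\in H_K$, $n$ and $j$ gives the two displayed bounds of the lemma.

It remains to find $q_K$. Let $N$ be Poisson with mean $2d$. By (2.5), there is a box $\mathsf B$ centred at the origin such that
$$\sum_{y\notin\mathsf B}\mathbb P(\tau_y<\infty)\,\mathbb P(N\ge y_1-K-1)\le\tfrac12 .$$
Choose a larger box $\mathsf B'$ and a finite sequence of edges in $\mathsf B'\setminus\{0\}$ with the following effect: their transpositions exchange the sites of $H_K\cap\mathsf B$ with sites of $\{y_1=K+1\}\setminus\mathsf B$, and fix all other sites. Let $E$ be the event that during $(0,1]$ there is no examination and the edges meeting $\mathsf B'$ ring exactly in this sequence. Its probability is positive and does not depend on $\rho$.

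Given $E$, no label is infected at time $1$, and no label from $H_K$ is in $\mathsf B$. By tracing it backwards, we see that the label at $y\notin\mathsf B$ came from $H_K$ with probability at most $\mathbb P(N\ge y_1-K-1)$. The Markov property at time $1$ gives $\mathbb P(T_K=\infty\mid E)\ge1/2$. ∎

## 3 Regeneration times

For $r\in\mathbb R$ and $L\ge0$, let $\mathcal R(r,L)$ be the event that the processes started at all times $s\le r$

- make the same jumps after time $r+L$;
- agree on which examinations after time $r+L$ are first examinations of a label;
- examine after time $r+L$ no label that was infected by time $r$.

The goal of this section is the following result.

**Proposition 3.1.** *We have $\mathbb P(\mathcal R(r,L)^c)\le\psi(L)$. Moreover, $\mathbb P(X^1_t\le ct)\le\psi(t)$.*

Let $T_K(\sigma)$ be the duration $T_K$ for the process started at time $\sigma$. Suppose that $I^{[s]}_\sigma\subset H_K$. Then during $(\sigma,\sigma+T_K(\sigma))$ the processes started at $s$ and at $\sigma$ make the same jumps, and examine no label infected by time $\sigma$. We therefore look for many times at which the infected set lies in $H_K$.

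We use two concentration bounds. First, let $N$ be an increasing pure jump process with $N_0=0$, jumps of size at most $1$, and continuous compensator $\tilde N$. Then $\exp(N-2\tilde N)$ and $\exp(\tilde N/2-N)$ are supermartingales, so that
$$\mathbb P(N_t\ge2\tilde N_t+u)\le\mathrm e^{-u},\qquad\mathbb P(N_t\le\tilde N_t/2-u)\le\mathrm e^{-u}.\tag{3.1}$$
The second bound concerns families of non-overlapping intervals.

**Lemma 3.2.** *Let $(\mathcal H_n)_{n\ge n_0}$ be a filtration and let $\theta>0$. For $m<n$, let $\Theta_{m,n}\ge0$ be $\mathcal H_n$-measurable. Suppose that $\delta_m$ is $\mathcal H_m$-measurable and*
$$\sum_{n>m}\mathbb E\big[\mathrm e^{\theta\Theta_{m,n}}-1\mid\mathcal H_m\big]\le\theta\delta_m .$$
*Let $S$ be the supremum of $\sum_i\Theta_{m_i,n_i}$ over $m_1<n_1\le m_2<n_2\le\cdots$. Then $\mathbb P(S>\sum_m\delta_m+u)\le\mathrm e^{-\theta u}$.*

*Proof.* By monotone convergence we may assume that there are finitely many indices. Let $S_m$ be the supremum restricted to $m_1\ge m$. Then
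$$\mathrm e^{\theta S_m}\le\mathrm e^{\theta S_{m+1}}+\sum_{n>m}(\mathrm e^{\theta\Theta_{m,n}}-1)\,\mathrm e^{\theta S_n}.$$
Backward induction gives
$$\mathbb E\Big[\exp\Big(\theta S_m-\theta\sum_{j\ge m}\delta_j\Big)\Bigm|\mathcal H_m\Big]\le\mathrm e^{-\theta\delta_m}(1+\theta\delta_m)\le1,$$
and Markov's inequality concludes the proof. ∎

### 3.1 Reaching the front of the infected set

**Lemma 3.3.** *There is an integer $K$ such that, with probability at least $1-\psi(t)$, the tracer has at least $ct/\log t$ jump times $\sigma\le t$ with $I_\sigma\subset H_K$.*

*Proof.* We build a barrier that stays ahead of all infected labels, and show that it cannot keep up with the tracer unless the tracer often pushes it. We choose first a small $\varepsilon>0$, then a large $K\ge4$, and then take $t$ large. Events of probability $\psi(t)$ are discarded. The constants $c,C,c_2$ below do not depend on $\varepsilon$ or $K$. Put
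$$\ell=\log t,\quad G=\lceil\ell(\log\ell)^{3/2}\rceil,\quad M=\ell(\log\ell)^2,\quad\gamma(g)=g^{-1/2}\mathbf 1\{g\le G\}+1/\ell .$$

*Step 1: the barrier.* Assign all colours at the start. Let $w(ne_1)=cn^{-3/2}$ for $1\le n\le2G$ and $w=0$ elsewhere, with $c$ so small that $\|w\|\le1$ for every $G$. Each site $x$ is **probed** at rate $w(x)/M$, independently of everything else. Probes do not affect the dynamics.

We define a barrier $F_s$, with $F_0=K$, and the gap $g_s=F_s-X^1_s$. A probe at $ne_1$ at time $s$ is **used** if $g_{s-}\le G$ and $n>g_{s-}$. A label is **seen** once it has been examined or hit by a used probe. The barrier moves at speed $\varepsilon\gamma(g_s)$, and in addition it jumps as follows.

1. At each jump of the tracer, $F$ increases by $\varepsilon$. If the gap is then below $K$, we raise $F$ until the gap equals $K$. We call this a **tracer push**.
2. At each used probe, $F$ increases by $3G$.
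3. If a seen label moves to a site $x$ with $x_1>g$, we raise $F$ until $g=x_1$. We call this a **label push**.

Thus $g_s\ge K$, and all seen labels lie in $H_{g_s}$. At a tracer push we have $I_s\subset H_K$. It suffices to bound from below the number $P$ of tracer pushes up to time $t$.

*Step 2: the progress of the tracer.* Put
$$\Gamma'=\int_0^tg_s^{-1/2}\mathbf 1\{g_s\le G\}\,ds,\qquad\Gamma=\int_0^t\gamma(g_s)\,ds=\Gamma'+t/\ell.$$
When $g_s\le G$, used probes occur at a rate comparable to $g_s^{-1/2}/M$, and they fall on unseen labels. Hence, in the filtration of the clocks and the colours of seen labels, the number of used probes that find a hole has compensator at least $c\Gamma'/M$. In the filtration that contains all colours, the number of all probes that find a hole has compensator $\mathcal A_t(w)/M$.

Apply (3.1) with $u=\varepsilon t/(\ell M)$ to these two counts, and to the number $U$ of used probes. We get
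$$\mathcal A_t(w)\ge c\Gamma'-\varepsilon t/\ell,\qquad U\le C\Gamma/M.$$
For small $\varepsilon$, Lemma 2.1 and $G/M\to0$ now give
$$X^1_t\ge c_2(J_t+\Gamma),\qquad3GU\le\varepsilon\Gamma.\tag{3.2}$$

*Step 3: the label pushes.* Let $\sigma_1<\sigma_2<\cdots$ be the times of examinations and used probes, and write $\hat g_m=g_{\sigma_m}$. Just after $\sigma_m$, the label concerned is at least $\hat g_m/3$ behind the barrier.

Suppose that this label pushes the barrier at time $s$ without being examined in $(\sigma_m,s]$. Let $b$ be the increment of $B^1$ for this label over that interval. By (2.1),
$$b\ge\hat g_m/3+F_s-F_{\sigma_m}.\tag{3.3}$$
Each jump of the tracer raises $F$ by at least $\varepsilon$. So on $[\sigma_m,s]$ the gap is at most
$$\hat g_m+(1+1/\varepsilon)(F_s-F_{\sigma_m})\le3b/\varepsilon.$$
The speed of the barrier is then at least $\gamma_b:=\varepsilon\gamma(3b/\varepsilon)$, and therefore $s-\sigma_m\le b/\gamma_b$.

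Call an integer $b\ge\hat g_m/3$ **fast** for $m$ if this walk first increases by $b$ within time $b/\gamma_b$ after $\sigma_m$. By (2.2), this has conditional probability at most $\exp(-b\gamma_b/8)$. If $\sigma_m\le t$, let $\Theta_{m,n}$ be the largest fast $b$ whose hitting time lies in $(\sigma_{n-1},\sigma_n]$. Set $\Theta_{m,n}=0$ if there is none, or if $\sigma_m>t$.

The total size of the label pushes up to time $t$ is at most the variable $S$ of Lemma 3.2. Indeed, take the last label push, and the last preceding time $\sigma_m$ that concerns the pushing label. By (3.3), the label pushes after $\sigma_m$ add up to at most the corresponding $b$. Now repeat the argument before $\sigma_m$.

Take $\theta=\varepsilon/(16\ell)\le\gamma_b/16$, and let $\mathcal H_m$ be the past at time $\sigma_m$. Then
$$\frac1\theta\sum_{n>m}\mathbb E\big[\mathrm e^{\theta\Theta_{m,n}}-1\mid\mathcal H_m\big]\le\sum_{b\ge\hat g_m/3}b\,\mathrm e^{-b\gamma_b/16}\le C_\varepsilon\hat g_m^{-2}+\ell^{-2}.$$
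For $b\le\varepsilon G/3$ we used $b\gamma_b\ge c_\varepsilon\sqrt b$. For larger $b$ we used $\gamma_b\ge\varepsilon/\ell$ and $G/\ell\ge(\log\ell)^{3/2}$.

Since $\hat g_m\ge g_{\sigma_m-}-1$, the right side is at most $\varepsilon\gamma(g_{\sigma_m-})$ once $K$ and $t$ are large. Lemma 3.2 and (3.1) give
$$S\le\varepsilon\sum_{\sigma_m\le t}\gamma(g_{\sigma_m-})+\varepsilon t/\ell\le C\varepsilon\Gamma.$$

*Step 4: conclusion.* A tracer push has size at most $1$. Adding up all movements of the barrier and using (3.2), we find
$$c_2(J_t+\Gamma)\le X^1_t\le F_t-K\le P+C\varepsilon(J_t+\Gamma).$$
For small $\varepsilon$ this gives $P\ge c_2\Gamma/2\ge ct/\ell$. ∎

From now on $K$ is the constant of Lemma 3.3.

**Lemma 3.4.** *With probability at least $1-\psi(t)$, there is a jump time $\sigma\le t$ with $I_\sigma\subset H_K$ and $T_K(\sigma)=\infty$.*

*Proof.* Let $t$ be a large integer, and call a jump time $\sigma$ good if $I_\sigma\subset H_K$. Begin a trial at the first good time. A trial begun at $\sigma$ lasts for time $T_K(\sigma)$, and the next one begins at the first good time at or after its end.

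Given the past, the duration of a trial, together with the number of jumps made in it by the process started at $\sigma$, has the law of $(T_K,J_{T_K})$. The trial uses up at most $1+J_{T_K}$ good times. By Lemma 2.2 and convexity, for $\theta=\eta/\log t$ with $\eta>0$ small,
$$\mathbb E\big[\mathrm e^{\theta(1+J_{T_K})};\,T_K\le t\big]\le1-q_K/2 .$$
So the probability that an initial run of trials, each lasting at most $t$, uses up $ct/\log t$ good times is at most
$$\mathrm e^{-c\theta t/\log t}\sum_{k\ge1}(1-q_K/2)^k\le\psi(t).$$
The probability that some trial has a finite duration exceeding $t$ is at most $q_K^{-1}\mathbb P(t<T_K<\infty)\le\psi(t)$. Now apply Lemma 3.3. ∎

### 3.2 Simultaneous regeneration

Given an integer $K'\ge1$, call an integer time $n$ **clear** if $I^{[s]}_n\subset H_{K'}$ for all $s\le n$. This event belongs to $\mathcal F_n$.

**Lemma 3.5.** *There is $K'$ such that, with probability at least $1-\psi(t)$, at least half of the integers $1,\dots,t$ are clear.*

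*Proof.* For integers $m<n$, let $\mathcal B_{m,n}$ be the event that $I^{[s]}_n\subset H_{K'}$ holds for all $s\in[m+1,n]$, but not for all $s\in[m,n]$. It depends only on the noise in $(m,n]$. If $n$ is not clear, then some $\mathcal B_{m,n}$ occurs. We claim that, uniformly in $K'$,
$$\mathbb P(\mathcal B_{m,n})\le\psi(n-m).\tag{3.4}$$

We may assume that $n-m\ge4$. It suffices to consider the starting times $s$ that equal $m$ or are examination times. On $\mathcal B_{m,n}$, take the last such $s\le n$ with $I^{[s]}_n\not\subset H_{K'}$. Then $s<m+1$.

By Lemma 3.4 and a union bound over $s$, outside probability $\psi(n-m)$ there is an examination time $\sigma\in(s,s+(n-m)/2]$ with $I^{[s]}_\sigma\subset H_K$ and $T_K(\sigma)=\infty$. By the choice of $s$ we have $I^{[\sigma]}_n\subset H_{K'}$. Hence a label of $I^{[s]}_\sigma$, which is not examined after $\sigma$, lies outside $H_0$ at time $n$.

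For each $s$, $\sigma$ and label, this has conditional probability at most $\psi(n-m)$, by (2.1) and (2.4). The expected number of such triples is $O((n-m)^2)$. This proves (3.4).

For fixed $j$, we have $\mathbb P(\mathcal B_{0,j})\to0$ as $K'\to\infty$, uniformly in $\rho$. By (3.4), we can choose $\eta>0$ and then $K'$ such that
$$\sum_{j\ge1}j\,\mathrm e^{\eta\varphi(j)}\,\mathbb P(\mathcal B_{0,j})\le\tfrac18 .$$
Apply Lemma 3.2 with $\theta=\eta/\Lambda(t)^2$ and with $\Theta_{m,n}=(n-m)\mathbf 1_{\mathcal B_{m,n}}$ for $1\le n\le t$ and $n-m\le t$. We can take $\delta_m=1/8$ for the at most $2t$ relevant values of $m$. It follows that $\mathbb P(S>t/2)\le\psi(t)$.

By (3.4), we may discard all $\mathcal B_{m,n}$ with $1\le n\le t$ and $n-m>t$. Covering greedily from the right, we then see that at most $S$ of the integers $1,\dots,t$ fail to be clear. ∎

*Proof of Proposition 3.1.* Run the trials of Lemma 3.4 with clear positive integers in place of good times, and with $K'$ in place of $K$. A trial uses up at most $1+T_{K'}$ clear integers. By Lemma 2.2, for $\theta=\eta/\log^2t$ with $\eta$ small,
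$$\mathbb E\big[\mathrm e^{\theta(1+T_{K'})};\,T_{K'}\le t\big]\le1-q_{K'}/2.$$
The same argument, now with Lemma 3.5, shows that with probability at least $1-\psi(t)$ there is a clear $n\in[1,t]$ with $T_{K'}(n)=\infty$. After such a **regeneration time**, every process started earlier follows the process started at $n$ and examines no previously infected label. So $\mathcal R(0,t)$ holds, and the first claim follows by stationarity of the noise.

At a clear time $n\ge1$, the label at $(K'+1)e_1$ is uninfected. With conditional probability at least $c$, it is carried to $e_1$ during $(n,n+1]$ and is then examined by the jump clock with mark $0$. By Lemma 3.5 and comparison with a binomial variable, $\mathbb P(J_t\le ct)\le\psi(t)$. Lemma 2.1 gives the second claim. ∎

By the Borel–Cantelli lemma, $\mathcal R(-2j,j)$ holds for all large $j$. So the jumps and the first examinations stabilise as the starting time tends to $-\infty$. This defines the process started at $-\infty$. We write $\bar X$ for its tracer, normalised by $\bar X_0=0$.

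The increments of $\bar X$ are stationary and ergodic, and $\sup_{t\ge0}|X_t-\bar X_t|$ has all moments by Proposition 3.1. The ergodic theorem and reflection symmetry give $X_t/t\to ve_1$, where $\mathbb E\bar X_t=tve_1$. The second claim of Proposition 3.1 shows that $v>0$.

## 4 Asymptotic expression for the density profile

### 4.1 The profile as a Green function

Let $\mathbb P^0$ be the law of the noise with an additional examination at time $0$. Its clock is chosen in proportion to the rates, and it has an independent mark. By the Mecke formula, the expectation of a sum over examinations is $\beta$ times the time integral of the corresponding $\mathbb P^0$-expectation.

For $0<\sigma\le1$ we have $\mathcal R(r+1,L-1)\subset\mathcal R(r+\sigma,L)$. Summing over the examinations in $(0,1]$ and using the Cauchy–Schwarz inequality, we get
$$\mathbb P^0(\mathcal R(r,L)^c)\le\psi(L).\tag{4.1}$$

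Consider the process started at $s\in[-\infty,0)$, and **tag** the label examined at time $0$. Let $Z^{[s]}_u$ be its position at time $u\ge0$, and put
$$\chi^{[s]}=\mathbf 1\{\text{this is its first examination}\}\cdot(\text{mark at time }0-\rho).$$
Then $\chi^{[s]}$ is $\mathcal F_0$-measurable and $\mathbb E^0\chi^{[s]}=0$. We write $Z$ and $\chi$ when $s=-\infty$.

**Lemma 4.1.** *Uniformly in $s\in[-\infty,0)$,*
$$\mathbb P^0\big(Z^{[s]}_u\cdot e_1>-cu\text{ for some }u\ge L\big)\le\psi(L).\tag{4.2}$$
*The law of $\xi_t$ converges, and*
$$h(x)=\beta\int_0^\infty f_u(x)\,du,\qquad\text{where } f_u(x)=\mathbb E^0\big[\chi\mathbf 1\{Z_u=x\}\big].\tag{4.3}$$
*For $x_1\ge0$ we have $|h(x)|\le\psi(|x|)$.*

*Proof.* Let $j$ be a large integer and let $\eta>0$ be small. On $\mathcal R(0,\eta j)$ we have, for $u\in[j,j+1]$,
$$Z^{[s]}_u=Z^{[s]}_{\eta j}+(B_u-B_{\eta j})-(X_u-X_{\eta j}).$$
Except with probability exponentially small in $j$, the right side is within $C\eta j$ of $-X_j$ on the whole interval. Proposition 3.1 and (4.1) give (4.2).

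Fix a finite set of sites, and let $t\le t'\le t+1$. Compare the processes started at $-t$ and $-t'$. By the Mecke formula and (4.2), with probability $1-O(\psi(t))$ neither of them has, in this set at time $0$, a label infected by time $-t/2$. If $\mathcal R(-t,t/2)$ also holds, they have the same infected sites and colours in this set. Hence the marginals of $\xi_t$ and $\xi_{t'}$ differ by $O(\psi(t))$, which proves convergence.

Uninfected labels contribute nothing to $\mathbb E[\xi_t(x)]-\rho$. Indexing the infected labels by their first examinations, we get
$$\mathbb E[\xi_t(x)]-\rho=\beta\int_0^t\mathbb E^0\big[\chi^{[u-t]}\mathbf 1\{Z^{[u-t]}_u=x\}\big]\,du.$$
By (4.2), dominated convergence applies and yields (4.3). If $x_1\ge0$, we bound $f_u(x)$ by a Poisson tail for $u\le c|x|$, and by (4.2) for larger $u$. ∎

### 4.2 Decoupling of the tagged label

Under $\mathbb P$, let $B'$ be an independent simple random walk of rate $1$ per direction, and put $W=B'-\bar X$.

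**Lemma 4.2.** *Let $r\ge0$ and $L\ge1$. Under $\mathbb P^0$, consider the noise up to time $r$ and the path $(Z_{r+L+u}-Z_{r+L})_{u\ge0}$. Their joint law is within total variation distance $\psi(L)$ of the law in which the path is replaced by an independent copy of $W$. Moreover,*
$$\big|\mathbb E^0[\chi\,\mathrm e^{ik\cdot Z_u}]\big|\le\mathrm e^{-cu|k|^2}+\psi(u),\qquad k\in[-\pi,\pi]^d.\tag{4.4}$$
*The same statements hold under $\mathbb P$ for $W$, with $B'$ included in the noise and with $1$ in place of $\chi$.*

*Proof.* For $W$ this is immediate from Proposition 3.1. For $Z$, put $r'=r+L$, and let $B$ be the free walk of the tagged label.

From the noise $\omega$ we form a second noise $\omega'$. At every time $u>r'$, we replace the clocks of the $2d$ edges at $Z_{u-}$ by independent ones, with new marks where needed. After time $r'$, the clocks of $\omega'$ and the counting processes of the jumps of $B$ have constant intensities and no common jumps. By Watanabe's characterisation of the Poisson process, they are independent Poisson processes, independent of $\mathcal F_{r'}$. Thus $\omega'$ has law $\mathbb P^0$ and is independent of $B_{r'+\cdot}-B_{r'}$.

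We claim that $\bar X(\omega')=\bar X(\omega)$ with probability at least $1-\psi(r')$. Let $u\in r'+\{0,1,2,\dots\}$, and let $\eta>0$ be small. By (4.1) and (4.2), the following hold outside probability $\psi(u)$.

- In each noise, the jumps of $\bar X$ in $(u,u+1]$ are those of the process started at $u-\eta u$.
- In $\omega$, the infected labels of that process stay within distance $C\eta u$ of the origin until time $u+1$.
- We have $|Z|\ge cu/2$ throughout $[u-\eta u,u+1]$.

The tracer and the infected labels use only the examinations and the clocks of edges at infected labels. For small $\eta$, none of the clocks used in this way by the process started at $u-\eta u$ has been replaced. So the jumps in $(u,u+1]$ agree. Summing over $u$ proves the claim.

By (4.1), the tagged label is examined after $r'$ with probability at most $\psi(r')$. Hence, with probability at least $1-\psi(r')$,
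$$Z_u-Z_{r'}=(B_u-B_{r'})-(\bar X_u-\bar X_{r'})(\omega')\qquad\text{for all }u\ge r'.\tag{4.5}$$
At a further cost $\psi(L)$ we may replace $\bar X$ by $X^{[r]}$. The resulting path is independent of $\mathcal F_r$, and its law is within $\psi(L)$ of that of $W$. This is the first statement.

For (4.4), use (4.5) with $r'=u/2$ and condition on $\omega'$, which determines $\chi$ and $Z_{r'}$. ∎

Put $\hat Z_u=Z_u+uve_1$ and $\hat W_u=W_u+uve_1$. Then $\hat W$ is centred and has stationary increments. Write $V_k(u)=\mathbb E(k\cdot\hat W_u)^2$. By Poisson tail bounds, Lemma 4.2 also applies, with error $\psi(L)$, to polynomials of fixed degree in increments over times of order $L$.

**Lemma 4.3.** *There are $a\in\mathbb R$ and diagonal matrices $Q$ and $\Sigma\ge2I$, each with equal entries in positions $2,\dots,d$, such that for $|k|\le1$ and $L'\ge L\ge1$,*
$$\mathbb E^0[\chi\hat Z_L]=ae_1+O(\psi(L)),\qquad\mathbb E^0[\chi(k\cdot\hat Z_L)^2]=k\cdot Qk+O(\psi(L)),$$
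$$V_k(L')-V_k(L)=(L'-L)\,k\cdot\Sigma k+O(\psi(L)).$$
*For every $\varepsilon>0$, the probabilities of $|\hat Z_u|>u^{1/2+\varepsilon}$ and of $|\hat W_u|>u^{1/2+\varepsilon}$ decay faster than any power of $u$.*

*Proof.* Let $0<\delta\le1$ and $Y=k\cdot(\hat Z_{L+\delta}-\hat Z_L)$. Since $\mathbb E^0\chi=0$, Lemma 4.2 gives $\mathbb E^0[\chi Y]=O(\psi(L))$. The corresponding increment of the second moment is
$$\mathbb E^0\big[\chi Y\big(Y+2k\cdot(\hat Z_L-\hat Z_{L/2})\big)\big]+2\,\mathbb E^0\big[\chi(k\cdot\hat Z_{L/2})Y\big].$$
Both terms are $O(\psi(L))$, the first because $\mathbb E^0\chi=0$ and the second because $\hat W$ is centred. This gives the first two limits with their rates.

Next, by stationarity,
$$V_k(L+\delta)-V_k(L)=V_k(\delta)+2\,\mathbb E\big[(k\cdot\hat W_\delta)\;k\cdot(\hat W_{L+\delta}-\hat W_\delta)\big].$$
By Lemma 4.2, this converges at rate $\psi(L)$. The limit is bounded and additive in $\delta$, hence linear in $\delta$. This defines $\Sigma$, and $B'$ contributes $2I$ to it. The form of all three limits follows from the symmetry under reflections and permutations of the last $d-1$ coordinates.

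Finally, cut $[0,u]$ into blocks of equal length $L\asymp u^{\varepsilon}$, and set the first block aside. By Lemma 4.2, the increments over the even blocks are within total variation distance $u\psi(L)$ of independent copies of $\hat W_L$. The same holds for the odd blocks. A sum of at most $u/L$ such copies has $m$-th moment $O((uL)^{m/2})$ for every even $m$. Markov's inequality gives the last statement. ∎

In particular, the limit $\sigma^2$ in Theorem 1.1 exists, and $\Sigma_{22}=2+\sigma^2$.

### 4.3 Proof of Theorem 1.1

It remains to prove (1.1). We do so with
$$A=\frac{\beta}{2v}\Big(Q_{22}+\frac{a\,\Sigma_{22}}v\Big).\tag{4.6}$$
Fix a small $\varepsilon>0$, and put $L=n^\varepsilon$ and $\zeta=n^{-1/2+2\varepsilon}$. A quantity is **negligible** if it decays faster than any power of $n$.

*Step 1: characteristic functions.* Let $|k|\le n^{-1/2+\varepsilon}$, so that $L|k|\le\zeta$, and let $u\ge3L$. For $Y=\hat Z$ or $Y=\hat W$, put
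$$\Delta_1=k\cdot Y_L,\qquad\Delta_j=k\cdot(Y_{jL}-Y_{(j-1)L})\ \ (j=2,3),\qquad E_j=\mathrm e^{ik\cdot(Y_u-Y_{jL})}.$$
Then
$$\mathrm e^{ik\cdot Y_u}=E_1+(\mathrm e^{i\Delta_1}-1)E_2+(\mathrm e^{i\Delta_1}-1)(\mathrm e^{i\Delta_2}-1)E_3+O(|\Delta_1\Delta_2\Delta_3|).\tag{4.7}$$
In each term, $E_j$ is separated by time $L$ from the other factors and from $\chi$. So expectations factorise up to negligible errors, by Lemma 4.2.

Write $\phi_u=\mathbb E\,\mathrm e^{ik\cdot\hat W_u}$, and note that $\phi_{u-jL}=\phi_u+O(\zeta)$ for $j\le3$. For $Y=\hat W$ we have $\mathbb E\Delta_1=0$ and
$$\mathbb E[\Delta_1^2+2\Delta_1\Delta_2]=V_k(2L)-V_k(L).$$
Hence (4.7) and Lemma 4.3 give
$$\phi_u-\phi_{u-L}=-\tfrac L2(k\cdot\Sigma k)\,\phi_u+O(\zeta^3).\tag{4.8}$$
Equivalently, $\phi_u=\mathrm e^{-Lk\cdot\Sigma k/2}\phi_{u-L}+O(\zeta^3)$. Iterating, we get for $u\le Cn$
$$\phi_u=\mathrm e^{-uk\cdot\Sigma k/2}+O(n\zeta^3).\tag{4.9}$$

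For $Y=\hat Z$, both $\mathbb E^0[\chi E_1]$ and $\mathbb E^0[\chi\Delta_2^2]$ are negligible, because $\mathbb E^0\chi=0$. Also $\Delta_1^2+2\Delta_1\Delta_2=(k\cdot\hat Z_{2L})^2-\Delta_2^2$. Therefore
$$\mathbb E^0[\chi\,\mathrm e^{ik\cdot\hat Z_u}]=\big(iak_1-\tfrac12k\cdot Qk\big)\phi_u+O(\zeta^3).\tag{4.10}$$

*Step 2: removal of the first order term.* Let $p_u(x)=\mathbb P(W_u=x)$. Write $\tilde f_u$ and $\tilde p_u$ for the Fourier transforms, so that $\tilde p_u=\mathrm e^{-iuvk_1}\phi_u$. By (4.8),
$$\tilde p_u-\tilde p_{u-L}=\big(-iLvk_1+\tfrac12L^2v^2k_1^2-\tfrac L2k\cdot\Sigma k\big)\tilde p_u+O(\zeta^3).$$
Combining this with (4.10) gives
$$\tilde f_u+\frac a{vL}(\tilde p_u-\tilde p_{u-L})=-\tfrac12(k\cdot\Xi k)\,\tilde p_u+O(\zeta^3),$$
where $\Xi$ is the diagonal matrix
$$\Xi=Q+\frac av\Sigma-aLv\,e_1e_1^{\mathsf T}.$$

Let $\mathcal N_u$ be the centred Gaussian density on $\mathbb R^d$ with covariance $u\Sigma$. Let $\mathcal T$ be the window of times $|u-n/v|\le n^{1/2+\varepsilon}$. For $u\in\mathcal T$, the frequencies $|k|>n^{-1/2+\varepsilon}$ contribute negligibly to Fourier inversion, by Lemma 4.2. On the remaining frequencies, (4.9) allows us to replace $\phi_u$ by the Gaussian, with a total error $O(n^{-3/2+9\varepsilon})$ in the integrand. We obtain, uniformly in $x\in\mathbb Z^d$ and $u\in\mathcal T$,
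$$f_u(x)+\frac a{vL}\big(p_u(x)-p_{u-L}(x)\big)=\frac12\sum_{j=1}^d\Xi_{jj}\,\partial_j^2\mathcal N_{n/v}(x+uve_1)+O\big(n^{-(d+3)/2+(d+9)\varepsilon}\big).\tag{4.11}$$
Here we also replaced $\mathcal N_u$ by $\mathcal N_{n/v}$, using $\partial_u\partial_j^2\mathcal N_u=O(n^{-(d+4)/2})$.

*Step 3: integration in time.* Take $x=(-n,y)$. The times outside $\mathcal T$ contribute negligibly to (4.3). For $u\le cn$ this is a Poisson tail bound, and for the other times it is the last statement of Lemma 4.3.

Now integrate (4.11) over $\mathcal T$. The difference $p_u-p_{u-L}$ leaves only terms within $L$ of the endpoints of $\mathcal T$, and these are negligible by Lemma 4.3. The term $j=1$ is a derivative in $u$, so its integral is negligible too. Up to a negligible error, the terms $j\ge2$ integrate to
$$\frac{\Xi_{22}}{2v}\,\Delta\mathcal G_{n\Sigma_{22}/v}(y).$$
The error integrates to $O(n^{-(d+2)/2+(d+10)\varepsilon})$. Since $\varepsilon$ is arbitrary, (1.1) holds with the amplitude (4.6). ∎

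## 5 The amplitude of the wake

Theorem 1.2 rests on the following two propositions.

**Proposition 5.1.** *The functions $v$, $\Sigma_{22}$, $a$ and $Q_{22}$ of $\rho$ are infinitely differentiable on $[0,1)$. On each compact subinterval of $(0,1)$, the function $\Pi=vQ_{22}+a\Sigma_{22}$ satisfies*
$$|\Pi^{(k)}|\le C^{k+1}\big(k\Lambda(k)\big)^k,\qquad k\ge1 .$$

**Proposition 5.2.** *We have $A(0)=0$ and $A'(0)>0$.*

*Proof of Theorem 1.2.* By (4.6), $A=\beta\Pi/(2v^2)$, so $A$ is smooth. We use the Denjoy–Carleman theorem [8, Theorem 1.3.8] in the following form. Suppose that $|f^{(k)}|\le C^{k+1}m_k^k$ on an interval, where $(m_k)$ is increasing and $\sum1/m_k=\infty$. If $f$ and all its derivatives vanish at one point, then $f=0$.

The sequence $m_k=k\Lambda(k)$ satisfies this condition. If zeros of $A$ accumulated at a point of $(0,1)$, then all derivatives of $\Pi$ would vanish there, by Rolle's theorem. So $A$ would vanish on $(0,1)$, contradicting Proposition 5.2. That proposition also excludes accumulation at $0$. ∎

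### 5.1 Regularity in the density

*Proof of Proposition 5.1.* For an integer $L\ge2$, put $Y_u=X^{[-L]}_u-X^{[-L]}_0$ and define
$$v_L=\mathbb E[Y_1\cdot e_1],\qquad\Sigma_L=2+\mathbb E\big[(Y_{L+1}\cdot e_2)^2-(Y_L\cdot e_2)^2\big],$$
$$a_L=\mathbb E^0\big[\chi^{[-L]}\,Z^{[-L]}_L\cdot e_1\big],\qquad Q_L=\mathbb E^0\big[\chi^{[-L]}(Z^{[-L]}_L\cdot e_2)^2\big].$$
By Proposition 3.1, (4.1) and Lemma 4.3, these are within $\psi(L)$ of $v$, $\Sigma_{22}$, $a$ and $Q_{22}$, uniformly on $[0,\rho_1]$.

Let $F_L$ be one of these four functions of $\rho$. It involves only the marks of the $N$ examinations in $(-L,L+1]$. Apart from the added examination, $N$ is Poisson with mean $O(L)$. Given the examinations and their marks, the integrand has conditional expectation $O((L+N)^2)$.

Sum over the marks with weights $z$ and $1-z$, and replace $\rho$ by $z$ in $\chi^{[-L]}$. This extends $F_L$ to an entire function with
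$$|F_L(z)|\le CL^2\exp\big(CL(|z|+|1-z|-1)\big),\qquad|z|\le2.\tag{5.1}$$
Cauchy's estimate on discs of radius $1/L$ gives $|F_L^{(k)}|\le C_kL^{k+2}$ on $[0,1]$. Apply the interpolation inequality
$$\|f^{(k)}\|_\infty\le C_k\big(\|f\|_\infty+\|f\|_\infty^{1/2}\|f^{(2k)}\|_\infty^{1/2}\big)$$
on $[0,\rho_1]$ to $f=F_{L+1}-F_L$. It shows that $F_L$ converges uniformly together with all its derivatives. This proves smoothness.

Next let $\rho$ range over a compact subinterval of $(0,\rho_1)$. Put $\Pi_L=v_LQ_L+a_L\Sigma_L$ and $R_L=\Pi_{L+1}-\Pi_L$. Consider the disc of radius $\eta/\Lambda(L)$ about $\rho$, with $\eta$ small. On this disc, $|z|+|1-z|-1\le C(\operatorname{Im}z)^2$. So (5.1) gives
$$|R_L|\le CL^4\exp(C\eta^2\varphi(L))$$
on the disc, while $|R_L|\le\psi(L)$ on its real diameter.

We apply the two-constants theorem to both half-discs. It states that a holomorphic function bounded by $M\ge1$ on a disc, and by $m\le1$ on a diameter, is bounded by $m^\alpha M$ on the concentric disc of half the radius, where $\alpha>0$ is absolute. For small $\eta$ we obtain $|R_L|\le\psi(L)$ on the smaller disc. By Cauchy's estimate,
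$$|R_L^{(k)}(\rho)|\le k!\,(C\Lambda(L))^k\psi(L).$$
For $L\le k^3$ we have $\Lambda(L)\le C\Lambda(k)$. For $L>k^3$ we have $\Lambda(L)^k\le\exp(L^{1/3}\log\Lambda(L))$, which is absorbed by $\psi(L)$. Summing over $L$, and noting that $\Pi_2$ is entire, gives the stated bound. ∎

### 5.2 The amplitude at small density

*Proof of Proposition 5.2.* At $\rho=0$ we have $\chi=0$, so $a$, $Q_{22}$ and $A$ vanish. In the rest of the proof, $v$ and $D$ denote their values at $\rho=0$, namely
$$v=p(e_1)-p(-e_1),\qquad D=(2+2\kappa)/v.$$
Put $\Phi(x)=x_2^2+Dx_1$. Let $E_L$ be the event that, for the process started at $-L$, the examination at time $0$ is a first examination. Let $Z^{(i)}$ be the path of the tagged label when the mark at time $0$ is set to $i\in\{0,1\}$. Averaging over this mark gives
$$Q_L+Da_L=\rho(1-\rho)\,\mathbb E^0\big[\mathbf 1_{E_L}\big(\Phi(Z^{(1)}_L)-\Phi(Z^{(0)}_L)\big)\big].$$
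The derivatives of $Q_L$ and $a_L$ converge, as shown in Section 5.1. So (4.6) yields
$$A'(0)=\frac{m_1-m_0}{2v},\qquad m_i=\lim_{L\to\infty}\beta\,\mathbb E^0\big[\mathbf 1_{E_L}\Phi(Z^{(i)}_L)\big],\tag{5.2}$$
where all other marks are now $0$. We compute the two limits.

The tagged label moves as a random walk that jumps by $e$ at rate $r(e)=1+p(-e)$, except that a jump into the origin is replaced by an examination. After an examination at $e$, a label of colour $1$ stays at $e$. A label of colour $0$ stays at $e$ if the edge clock rang, and moves to $-e$ if the jump clock rang.

The function $\Phi$ is harmonic for the rates $r$, and $\Phi(0)=0$. The walk has non-zero drift and $d\ge2$, so the number of examinations of the label has a geometric tail. Dynkin's formula gives
$$m_i=\beta\,\mathbb E^0\Big[\mathbf 1_{E_\infty}\sum_{\sigma\ge0}\Phi(Z^{(i)}_\sigma)\Big],$$
where the sum is over the examinations of the tagged label.

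*Colour $0$.* This is the stationary process at density $0$. Each examination belongs to exactly one label, and this label has exactly one first examination. By stationarity, $m_0$ is therefore the mean contribution of all examinations per unit time:
$$m_0=\sum_e\big(\Phi(e)+p(e)\Phi(-e)\big)=\sum_er(e)\Phi(e)=0.$$

*Colour $1$.* Let $\mu(e)$ be the rate of first examinations at $e$. Let $P(e,e')$ be the probability that the walk with rates $r$, started at $e$, hits the origin and first enters it from $e'$. The row sums of $P$ are less than one. With $N=\sum_{k\ge0}\mu P^k$, we have
$$m_1=\sum_eN(e)\Phi(e)=2N(e_2)+D\big(N(e_1)-N(-e_1)\big).\tag{5.3}$$
It suffices to show that $N(e_1)>N(-e_1)$. Put $b=r(-e_1)/r(e_1)>1$.

Traced backwards in time, a label jumps by $e$ at rate $r(-e)$, and a jump into the origin corresponds to an earlier examination. So $\mu(e)$ is $r(-e)$ times the probability that this reversed walk, started at $e$, avoids the origin. Reflecting paths in the hyperplane $\{x_1=0\}$ shows that the reversed walk is $b$ times as likely to hit the origin from $-e_1$ as from $e_1$. Hence $\mu(e_1)>\mu(-e_1)$.

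The same reflection, applied to the forward walk, gives
$$P(-e_1,\mp e_1)=P(e_1,\pm e_1)/b,\qquad P(e,e_1)=P(e,-e_1)\quad\text{for }e\ne\pm e_1.$$
A path from $e_1$ that first enters the origin from $-e_1$ must visit the hyperplane earlier. Reflecting the part after its first visit preserves its probability. Thus $\delta:=P(e_1,e_1)-P(e_1,-e_1)$ lies in $[0,1)$.

The equation $N=\mu+NP$ now gives
$$N(e_1)-N(-e_1)=\mu(e_1)-\mu(-e_1)+\delta\big(N(e_1)-N(-e_1)/b\big)>\delta\big(N(e_1)-N(-e_1)\big).$$
Therefore $N(e_1)>N(-e_1)$. By (5.2) and (5.3), $A'(0)>0$. ∎
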